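\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Linear programming bounds in high dimensions]{Linear programming bounds in homogeneous spaces: Integrable witness functions and their strength in high dimensions}
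\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the linear programming bound for sphere packings in every proper homogeneous space and for all continuous integrable witness functions. This includes the full conjecture of Cohn and Zhao. We then determine the optimal bound, up to a polynomial factor and uniformly in the radius, in Euclidean space and in the real, complex and quaternionic hyperbolic spaces. In dimension $n$ it equals
$n^{O(1)}(e/2\pi)^{n/2}\exp(\alpha(\pi^2n/6)^{1/3})$, where $-\alpha$ is the largest zero of the Airy function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Euclidean linear programming bounds}
Cohn and Elkies \cite{CE} bound the density of packings of $\R^n$ by balls of radius $r$ by $\mathrm{vol}(B(0,r))f(0)/\widehat f(0)$. Here $f\le0$ outside $B(0,2r)$, $\widehat f\ge0$ and $\widehat f(0)>0$. Let $\LP(\R^n)$ be the infimum of these bounds, which does not depend on $r$. Afkhami-Jeddi, Cohn, Hartman, de Laat and Tajdini \cite{ACHLT} conjectured that
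\begin{equation}\label{e:rate}
\LP(\R^n)=(e/2\pi)^{n/2}e^{o(n)},
\end{equation}
and this was proved by OpenAI \cite[Chapter 1, Theorem 1.1]{OAI}. Salmon \cite{Sal} has since found the exponential rates of the analogous programs for spherical and binary codes.

\subsection{Hyperbolic linear programming bounds}
Let $\triangle(r,\HH^n)$ be the optimal density, in the sense of Bowen and Radin \cite{BR}, of packings of real hyperbolic space by balls of radius $r$. Fix $x_0\in\HH^n$, write $\widehat f$ for the spherical transform, and put
\[
\LP(r,\HH^n)=\inf_f\ m_{\HH^n}(B(x_0,r))\frac{f(x_0)}{\widehat f(\mathbf 1)}.
\]
The infimum is over continuous, integrable, radial $f$ with $f\le0$ outside $B(x_0,2r)$, $\widehat f\ge0$ and $\widehat f(\mathbf 1)=\int f>0$. Cohn and Zhao \cite{CZ}, building on work of Cohn, Lurie and Sarnak, proved this bound for periodic packings and conjectured it in general. Wackenhuth \cite{Wac} proved it under the additional assumption that $f$ is a Harish-Chandra $L^1$-Schwartz function.

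We remove that assumption, and we compute the resulting bound. Let $-\alpha=-2.3381\ldots$ be the largest zero of the Airy function $\Ai$, and set
\[
\A_n=\Big(\frac e{2\pi}\Big)^{n/2}\exp\Big(\alpha\Big(\frac{\pi^2n}6\Big)^{1/3}\Big).
\]

\begin{mainthm}\label{t:1}
For all $n\ge2$ and $r>0$ we have $\triangle(r,\HH^n)\le\LP(r,\HH^n)$. There are absolute constants $C,n_0$ such that
\[
n^{-C}\A_n\le\LP(r,\HH^n)\le n^C\A_n\qquad\text{for all $n\ge n_0$ and all $r>0$.}
\]
\end{mainthm}

\subsection{Beyond hyperbolic space}
Both assertions hold more generally. Let $G$ be a locally compact second countable group and $K<G$ a compact subgroup. Let $d$ be a proper $G$-invariant metric on $X=G/K$ which induces the topology. Put $x_0=eK$, and let $m_X$ be the image of a left Haar measure $m_G$.

Let $\Lambda\subset X$ be a random set with $G$-invariant law whose points have mutual distances at least $2r$. Its \emph{intensity} is defined by $\E[\#(\Lambda\cap B)]=i(\Lambda)m_X(B)$. We define $\triangle(r,X)$ as the supremum of the densities $i(\Lambda)m_X(B(x_0,r))$. This is the quantity $\triangle_{\rm prob}$ of \cite[Section 4]{Wac}. It bounds the density of every generically measured packing, and it equals the Bowen--Radin optimal density in all the spaces covered by the main theorem of \cite{Wac}.

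\begin{definition}
A \emph{witness function of radius $r$} is a $K$-invariant function $f:X\to\R$ such that
\begin{enumerate}[(W1)]
\item $f(x)\le0$ if $d(x,x_0)\ge2r$,
\item $\int f\,dm_X>0$, and $\int f(x)\phi(x_0,x)\,dm_X(x)\ge0$ for every continuous $G$-invariant positive semidefinite kernel $\phi:X\times X\to\R$,
\item $f$ is continuous and integrable.
\end{enumerate}
We let $\LP(r,X)$ be the infimum of $m_X(B(x_0,r))f(x_0)/\int f\,dm_X$ over these $f$.
\end{definition}

For a Gelfand pair, the Bochner--Godement theorem shows that (W2) follows from the conditions $\widehat f\ge0$, $\widehat f(\mathbf 1)>0$ used in \cite{Wac}. In two-point homogeneous spaces the positive-definite spherical functions are real, and the two formulations are equivalent.

\begin{mainthm}\label{t:2}
For every $(G,K,d)$ as above and every $r>0$ we have $\triangle(r,X)\le\LP(r,X)$.
\end{mainthm}

In contrast with \cite{Wac}, the group need not be a Lie group or unimodular, $(G,K)$ need not be a Gelfand pair, and no Schwartz-like space is required. Our main result is the following.

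\begin{mainthm}\label{t:3}
There are absolute constants $C,n_0$ with the following property. If $X$ is a Euclidean space or a real, complex or quaternionic hyperbolic space of real dimension $n\ge n_0$, then
\[
n^{-C}\A_n\le\LP(r,X)\le n^C\A_n\qquad\text{for all }r>0.
\]
In particular $\triangle(r,X)\le n^C\A_n$.
\end{mainthm}

\begin{remark}
\begin{enumerate}[(i)]
\item These are all the noncompact two-point homogeneous Riemannian spaces of dimension $n>16$.
\item For $X=\R^n$ the theorem identifies the term $o(n)$ in \eqref{e:rate} as $(2.760\ldots)\,n^{1/3}+O(\log n)$.
\item Cohn and Zhao bound $\triangle(r,\HH^n)$ in terms of spherical codes, and the code bounds of \cite[Chapter 2]{OAI} and \cite{Sal} can be inserted there. The estimate $\triangle(r,\HH^n)\le(e/2\pi)^{n/2}e^{o(n)}$ needs only \eqref{e:rate} and a variant of their argument, see Lemma \ref{l:transfer}. To our knowledge the second term is new in every case, and so is the matching lower bound for $\LP$ in negative curvature, even at the exponential scale.
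\item We do not determine the power of $n$. The lower bound concerns the linear program and not the true packing density.
\end{enumerate}
\end{remark}

\subsection{Methods and proof}
Theorem \ref{t:2} rests on the positivity of the covariance of an invariant point process, as does the proof in \cite{Wac}. We smooth the process instead of approximating $f$ in a function space.

The framework for Theorem \ref{t:3} comes from \cite[Chapter 1]{OAI}. There the lower bound in \eqref{e:rate} is obtained by interpolating a Mellin transform across a strip, and the upper bound by prescribing a Mellin transform and using the saddle point method. The function $\Phi$ in Section \ref{s:Phi} is a form of the limiting solution of that strip problem.

Our starting point is that $\Phi$ vanishes to third order at the edge of the strip. In a window of logarithmic radii of width $n^{-2/3}$, the linear program therefore becomes an extremal problem for the Airy function. Its solution is $\Ai(x)^2/(x+\alpha)$, and optimality is certified by a quadrature formula at the zeros of $\Ai$. This pairing of a square divided by a linear factor with a Gauss quadrature is modelled on Levenshtein's bounds \cite{Lev}. To pass between geometries we use an averaging argument adapted from \cite{CZ} and the classical fractional integral relations between Jacobi functions \cite{Koo}.

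\subsection{Organization of the article}
Section \ref{s:back} contains the analytic preliminaries, and Section \ref{s:general} the proof of Theorem \ref{t:2}. In Section \ref{s:upper} we construct Euclidean witness functions. In Section \ref{s:lower} we prove the lower bound in $\HH^n$. Section \ref{s:transfer} combines these results into Theorems \ref{t:1} and \ref{t:3}.

\section{Background in harmonic analysis and special functions}\label{s:back}
Outside Section \ref{s:general}, $n$ is large. The letters $c,C$ and the symbols $O,\asymp$ refer to positive constants independent of $n$, $r$ and $f$. We write $\omega_n=2\pi^{n/2}/\Gamma(n/2)$.

\subsection{The spherical transform in rank one}\label{s:rankone}
We refer to \cite{Koo} for this subsection. Let $X$ be a real, complex or quaternionic hyperbolic space of real dimension $n$, and put $\mu=0,\frac12,\frac32$ respectively. Since Theorem \ref{t:3} is uniform in $r$, we may scale the metric as we like. With $t=d(x,x_0)$ and $v=\sinh^2t$ we take the radial volume element to be
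\[
\omega_n\sinh^{n-1}t\,\cosh^{2\mu}t\,dt=\frac{\pi^{n/2}}{\Gamma(n/2)}v^{n/2-1}(1+v)^{\mu-1/2}\,dv .
\]
Comparing derivatives in $r$ gives
\begin{equation}\label{e:vol}
m_X(B(x_0,r))\asymp n^{-1}\omega_n\sinh^nr\,\cosh^{2\mu-1}r .
\end{equation}
With $\rho=\frac{n-1}2+\mu$, the spherical functions are
\[
\varphi_\lambda={}_2F_1\Big(\frac{\rho+i\lambda}2,\frac{\rho-i\lambda}2;\frac n2;-v\Big),
\]
and $\widehat f(\lambda)=\int f\varphi_\lambda\,dm_X$. We have $\varphi_{i\rho}=1$ and $|\varphi_\lambda|\le\varphi_{i\Im\lambda}$. By Kostant's theorem \cite{Kos}, $\varphi_\lambda$ is positive-definite precisely for $\lambda\in\R\cup i[-\rho,\rho]$, except that in the quaternionic case the values with $\rho-2<|\Im\lambda|<\rho$ are omitted.

If $f$ is radial, continuous and integrable, and $\widehat f\ge0$ on $\R$, then
\begin{equation}\label{e:inv}
f=\int_\R\varphi_\lambda\,d\nu(\lambda)
\end{equation}
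for an even positive measure $\nu$ of mass $f(x_0)$. (Apply the Plancherel formula to $f*\psi*\psi^*$, with $\psi$ a compactly supported approximate identity, and use Fatou's lemma.) In particular $|f|\le f(x_0)\varphi_0$. On $\HH^n$ we also have Mehler's formula
\begin{equation}\label{e:mehler}
\varphi_\lambda(t)\sinh^{n-2}t=\frac{2^\rho\,\Gamma(n/2)}{\sqrt\pi\,\Gamma(\rho)}\int_0^t(\cosh t-\cosh x)^{\rho-1}\cos(\lambda x)\,dx .
\end{equation}

\subsection{The phase function}\label{s:Phi}
Define
\[
\Phi(z)=2\int_0^\infty\frac{\sinh(az)-az}{a^2(e^a+1)}\,da\qquad(|\Re z|\le1).
\]
This function is odd, continuous, holomorphic in the interior of the strip, and imaginary on the imaginary axis. Put $\gamma(s)=\Gamma(1+s)e^ss^{-s}$. By Stirling's formula, $|\gamma(s)|\asymp(1+|s|)^{1/2}$ for $\Re s\ge0$.

\begin{lemma}\label{l:Phi}
We have $\Phi'(z)=-\log(\frac{\pi z}2\cot\frac{\pi z}2)$, $\Phi(z)=\frac{\pi^2}{36}z^3+O(z^5)$ and $\Phi(1)=\log(2e/\pi)$. For $0\le x\le1$ and $y\in\R$,
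\begin{equation}\label{e:decay}
\Phi(x)-\Re\Phi(x+iy)\ge\frac14\int_{1-x}^{1+x}\log\Big(1+\frac{y^2}{q^2}\Big)dq\ge\frac x4\log(1+y^2).
\end{equation}
For $N>0$ and $0\le\Re s\le N$,
\begin{equation}\label{e:fe}
\frac{\Gamma(1+s)}{\Gamma(1+N-s)}\,e^{N\Phi(s/N)}=\frac{\gamma(s)}{\gamma(N-s)}\Big(\frac{2N}\pi\Big)^{2s-N}e^{N\Phi(1-s/N)}.
\end{equation}
\end{lemma}
\begin{proof}
Expanding $1/(e^a+1)$ gives $\Phi''(z)=\pi/\sin(\pi z)-1/z$. The first three formulas follow, since $\int_0^1\log\cot(\pi z/2)\,dz=0$. The left side of \eqref{e:decay} is
\[
\int_0^\infty\frac{2\sinh(ax)}{e^a+1}\,\frac{1-\cos ay}{a^2}\,da .
\]
Now use $\frac{2\sinh ax}{e^a+1}\ge\frac a2\int_{1-x}^{1+x}e^{-aq}dq$ and $\int_0^\infty(1-\cos ay)e^{-aq}\frac{da}a=\frac12\log(1+y^2/q^2)$. Finally, integrating $\Phi'(z)+\Phi'(1-z)=-\log(\pi^2z(1-z)/4)$ gives
\[
\Phi(z)-\Phi(1-z)=(1-z)\log(1-z)-z\log z+(2z-1)\Phi(1),
\]
which is \eqref{e:fe} with $z=s/N$.
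\end{proof}

We shall use parameters $N=n/2+O(1)$, and we always put
\[
T=(\pi^2N/3)^{1/3},\qquad\kappa=T/N\asymp T^{-2},\qquad\Phi_N(p)=N\Phi(p/T).
\]
Then $T=(\pi^2n/6)^{1/3}+o(1)$. Moreover $\Phi_N(p)$ is $T^3$ times a fixed function of $p/T$, and $\Phi_N(p)\to p^3/12$ locally uniformly.

\subsection{The Airy function}
We use standard facts from \cite[Chapter 9]{DLMF}. Let $-\alpha=a_1>a_2>\dots$ be the zeros of $\Ai$. The numbers $\Ai'(a_j)^{-2}$ are bounded. Powers of $\zeta$ are taken with $|\arg\zeta|\le\pi$.

\begin{lemma}\label{l:quad}
Let $Z$ be large with $\frac23Z^{3/2}\in\frac\pi4+\pi\Z$. If $h$ is holomorphic near the disc $|\zeta|\le Z$, then
\[
\bigg|\int_{-Z}^Zh(\zeta)\,d\zeta-\sum_{|a_j|<Z}\frac{h(a_j)}{\Ai'(a_j)^2}\bigg|\le CZ\max_{|\zeta|=Z}\big|h(\zeta)e^{\frac43\zeta^{3/2}}\big| .
\]
\end{lemma}
\begin{proof}
By the choice of $Z$, the asymptotic formulas for $\Ai$ give $|\Ai(\zeta)|\asymp Z^{-1/4}|e^{-\frac23\zeta^{3/2}}|$ on the whole circle $|\zeta|=Z$. Let $C_+,C_-$ be its upper and lower halves, oriented counterclockwise. Since $\Ai(\zeta)\pm i\Bi(\zeta)=2e^{\pm\pi i/3}\Ai(e^{\mp2\pi i/3}\zeta)$, we have $|1\pm i\Bi/\Ai|\le C|e^{\frac43\zeta^{3/2}}|$ on $C_\pm$. The Wronskian shows that $\Bi/\Ai$ has residue $-1/(\pi\Ai'(a_j)^2)$ at $a_j$. Hence
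\[
\int_{C_+}h\Big(1+i\frac{\Bi}{\Ai}\Big)-\int_{C_-}h\Big(1-i\frac{\Bi}{\Ai}\Big)=-2\int_{-Z}^Zh+2\sum_{|a_j|<Z}\frac{h(a_j)}{\Ai'(a_j)^2}.\qedhere
\]
\end{proof}

Call a continuous function $a:\R\to\C$, smooth away from $0$, a \emph{symbol} if
\[
|a(y)|\le C(1+|y|)^{-5/2},\qquad|y^ka^{(k)}(y)|\le C_k|y|^{1/2}(1+|y|)^{-3}\quad(k\ge1).
\]
If $a$ depends on parameters, the constants must not. For $j=0,1,2$ and $\Re p>0$ define $R_j$ by
\[
\int_\R e^{px}\frac{\Ai(x)^2}{(x+\alpha)^j}\,dx=e^{p^3/12}R_j(p).
\]
For $j=1,2$ the integral converges absolutely on $\Re p\ge0$.

\begin{lemma}\label{l:R}
The functions $R_1(iy)$ and $R_2(iy)$ are symbols. For real $p\ge0$,
\[
R_1(p)\asymp p^{1/2}(1+p)^{-3},\qquad R_2(p)\asymp(1+p)^{-9/2}.
\]
The corresponding upper bounds for $|R_j(p)|$ in terms of $|p|$ hold on $\Re p\ge0$.
\end{lemma}
\begin{proof}
It is classical that $R_0(p)=1/(2\sqrt{\pi p})$. This follows from the equation $y'''=4xy'+2y$ for $y=\Ai^2$ and the asymptotics of $\Ai$ at $-\infty$. Lemma \ref{l:quad} with $h=\Ai^2/(\zeta+\alpha)$, which vanishes at all $a_j$, has error $O(Z^{-1/2})$. Thus $R_1(0)=0$.

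With $\vartheta(p)=p^3/12+\alpha p$ we have
\begin{equation}\label{e:ode}
(e^\vartheta R_j)'=e^\vartheta R_{j-1}\qquad(j=1,2).
\end{equation}
Integrating from $0$ shows that $R_1/\sqrt p$ is entire and positive on $[0,\infty)$. It also shows that $R_2$ is an entire function plus $p^{3/2}$ times an entire function. By definition $R_2>0$ on $[0,\infty)$.

For $\Re p>0$ the Riemann--Lebesgue lemma gives
\[
R_j(p)=-\int_p^{p\pm i\infty}e^{\vartheta(q)-\vartheta(p)}R_{j-1}(q)\,dq,
\]
where the sign is that of $\Im p$. The exponential has modulus at most $1$ on this ray. Repeated integration by parts yields a full asymptotic expansion in descending powers of $p$, uniform on $\Re p\ge0$, with leading term $4^jp^{-2j}R_0(p)$. By \eqref{e:ode} the derivatives have such expansions too, so the expansion may be differentiated termwise. All the assertions follow.
\end{proof}

\section{General linear programming bound}\label{s:general}
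\begin{proof}[Proof of Theorem \ref{t:2}]
Let $f$ be a witness function of radius $r$, and let $\Lambda$ be an invariant random $2r$-separated set. For $0<\varepsilon<1$ choose a continuous kernel $\psi(x,y)\ge0$ which depends only on $d(x,y)$, vanishes for $d(x,y)>\varepsilon$, and satisfies $\int\psi(x,y)\,dm_X(y)=1$. Applying (W2) to $\int\psi(x,z)\psi(y,z)\,dm_X(z)$ and letting $\varepsilon\to0$ gives $f(x_0)\ge0$. We may therefore assume $i(\Lambda)>0$.

The random function $Z(x)=\sum_{q\in\Lambda}\psi(x,q)$ is nonnegative, continuous and bounded by a deterministic constant. Its mean is $i(\Lambda)$. Its covariance is a continuous invariant positive semidefinite kernel. Let $f_1=\chi f$, where $\chi\in C_c(X)$, $0\le\chi\le1$ and $\chi=1$ on $B(x_0,2r)$. Then $f\le f_1$ by (W1). Applying (W2) to the covariance, we get
\[
i(\Lambda)^2\int f\le\int f(y)\,\E[Z(x_0)Z(y)]\,dm_X(y)\le\E\Big[Z(x_0)\sum_{q\in\Lambda}\int f_1(y)\psi(y,q)\,dm_X(y)\Big].
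\]
If $Z(x_0)\ne0$, some $q\in\Lambda$ lies within $\varepsilon$ of $x_0$. Its term in the sum is at most $\sup\{f_1(y):d(y,x_0)\le2\varepsilon\}$, which tends to $f(x_0)$ as $\varepsilon\to0$. Every other term is at most the supremum of $\max(f_1,0)$ on $\{d(y,x_0)\ge2r-2\varepsilon\}$. This tends to $0$ by (W1), because $f_1\in C_c(X)$. The number of nonzero terms is bounded independently of $\Lambda$ and $\varepsilon$. Hence $i(\Lambda)^2\int f\le i(\Lambda)(f(x_0)+o(1))$, and the theorem follows.
\end{proof}

\section{Euclidean witness functions}\label{s:upper}
\begin{proposition}\label{p:upper}
For large $n$ we have $\LP(\R^n)\le n^C\A_n$.
\end{proposition}

In this section $N=n/2+1$ and $\delta=(\log n)/T$. For a function $R$ on the imaginary axis put
\[
\I R(x)=\frac1{2\pi}\int_\R e^{\Phi_N(iy)-ixy}R(iy)\,dy .
\]
If $\Phi_N(p)$ were equal to $p^3/12$, then $\I(R_1+\delta R_2)$ would be
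\[
w_\delta(x)=(x+\alpha+\delta)\frac{\Ai(x)^2}{(x+\alpha)^2}.
\]
This function has positive integral and is nonpositive for $x\le-\alpha-\delta$. We first show that a small correction restores these properties for the true $\Phi_N$.

\subsection{The sign condition}
Write $\Phi_N(iy)=-i\phi(y)$. Then $\phi(y)=T^3\phi_1(y/T)$, where $\phi_1$ is odd and $\phi_1'(y)=\frac3{\pi^2}\log(\frac{\pi y}2\coth\frac{\pi y}2)$. For $y>0$ it follows that
\begin{equation}\label{e:phi}
\phi''(y)\asymp\frac y{(1+y/T)^2},\qquad y|\phi''(y)|+y^2|\phi'''(y)|\le C\phi'(y)\le\frac{C'y^2}{1+y/T}.
\end{equation}

\begin{lemma}\label{l:osc}
Let $a$ be a symbol and $t\ge1$.
\begin{enumerate}[(i)]
\item We have $\int e^{i(ty-\phi(y))}a(y)\,dy=O(t^{-3/2})$.
\item If $a$ vanishes on $[-cT,cT]$, this integral is also $O(T^{-3})$.
\item We have $\int e^{i(ty-y^3/12)}(1+y^2/t)a(y)\,dy=O(t^{-3/2})$ whenever the integral converges absolutely.
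\end{enumerate}
\end{lemma}
\begin{proof}
Subtract from $a$ a fixed smooth bump function multiplied by $a(0)$. That part contributes $O(t^{-2})$, so we may assume $a(0)=0$. Split $a$ smoothly into dyadic pieces $|y|\asymp Y$. A piece and its derivatives $(y\partial_y)^k$ are $O(Y^{1/2}(1+Y)^{-3})$.

If $\phi'\le t/2$ on a piece, then the trivial bound and two integrations by parts, using \eqref{e:phi}, give $O(Y^{3/2}(1+tY)^{-2})$. These terms sum to $O(t^{-3/2})$. On any piece, van der Corput's second derivative test gives $O(Y^{-3}(1+Y/T))$, which proves (ii). The pieces on which $\phi'\le t/2$ fails satisfy $t\le CY^2/(1+Y/T)$, so their bounds sum to $O(t^{-3/2})$. This proves (i).

For (iii), the same argument with $T=\infty$ covers $Y\le C\sqrt t$. For larger $Y$ the derivative of the phase has size $Y^2$, and two integrations by parts give $O(t^{-1}Y^{-11/2})$.
\end{proof}

\begin{lemma}\label{l:compare}
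For all $t\ge\alpha+2\delta$,
\[
\I(R_1+\delta R_2)(-t)\le CT^{-2}t^{-1/2}(1+t/T^2)^{-1}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{l:osc}(i) we may assume $t\le cT^2$ for a small fixed $c$. We use the normal form of Chester, Friedman and Ursell \cite{CFU}, in the smooth version \cite[Theorem 7.5.13]{Hor}. It applies to a real smooth function of $(y,\theta)$ whose restriction to $\theta=0$ vanishes to order exactly three at $y=0$. Near the origin, a smooth increasing change of the variable $y$, depending smoothly on $\theta$, turns such a function into a cubic polynomial with constant leading coefficient and no quadratic term. Thus
\[
\theta y-\phi_1(y)=\theta'\eta-\eta^3/12+\theta''
\]
near $(0,0)$, where $\theta',\theta''$ are smooth functions of $\theta$ vanishing at $0$.

For small $\theta>0$ the left side has two critical points, with opposite critical values. Hence $\theta''=0$. The unique zero between the critical points is $y=0$, so it corresponds to $\eta=0$. For $\theta\ge0$ we can therefore write $y=\eta h(\eta,\theta)$ with $h$ smooth. Since $\phi_1(y)=y^3/12+O(y^5)$, we have
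\begin{equation}\label{e:h}
h=1+\theta h_1+\eta^2h_2
\end{equation}
with smooth $h_1,h_2$. Differentiating at $\eta=0$ gives $\theta'=\theta h(0,\theta)$.

Take $\theta=t/T^2$ and $t'=T^2\theta'=t+O(t^2/T^2)$. Then $t'\asymp t$ and $t'\ge\alpha+\delta$. Put $a_0(y)=(R_1+\delta R_2)(iy)$. Insert a cutoff $\psi(y/T)$ in the integral defining $\I$, where $\psi$ is smooth, has small support and equals $1$ near $0$. By Lemma \ref{l:osc}(ii) the error is $O(T^{-3})$. Substituting $y=\eta h$, with $h$ now evaluated at $(\eta/T,\theta)$, we obtain
\[
\frac1{2\pi}\int e^{i(t'\eta-\eta^3/12)}\tilde a(\eta)\,d\eta,\qquad\tilde a(\eta)=a_0(\eta h)\,\psi(\eta h/T)\,(h+\eta\partial_\eta h).
\]

We claim that $\tilde a-a_0=T^{-2}(t'+\eta^2)a$ for a symbol $a$. Where $|\eta|\ge cT$, both $\tilde a$ and $a_0$ have this form. Where $\psi=1$, the difference $a_0(\eta h)-a_0(\eta)$ is $h-1$ times a symbol, by the fundamental theorem of calculus. By \eqref{e:h}, the quotients of $h-1$ and $\eta\partial_\eta h$ by $T^{-2}(t'+\eta^2)$ are bounded, and their derivatives $(\eta\partial_\eta)^k$, $k\ge1$, are $O(\min(1,|\eta|))$. Multiplication by such functions preserves symbols, which proves the claim.

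Lemma \ref{l:osc}(iii) now gives
\[
\I(R_1+\delta R_2)(-t)=w_\delta(-t')+O(T^{-2}t^{-1/2}),
\]
and $w_\delta(-t')\le0$.
\end{proof}

\begin{lemma}\label{l:tail}
Let $R_3(p)=T^{-2}(T^{-1}+\sqrt p)^{-1}(1+p)^{-6}$. For large $n$ and all $t\ge1$, the number $\I R_3(-t)$ is positive, and
\[
\I R_3(-t)\asymp T^{-2}t^{-1/2}(1+t/T^2)^{-1}.
\]
\end{lemma}
\begin{proof}
We have $(T^{-1}+\sqrt p)^{-1}=\int_0^\infty e^{-pu}E(u)\,du$, where
\[
E(u)=\frac1\pi\int_0^\infty\frac{e^{-uq}\sqrt q}{T^{-2}+q}\,dq\asymp u^{-1/2}(1+u/T^2)^{-1}.
\]
The function $E$ is decreasing, and $|E'(u)|\le CE(u)/u$. Let $b=\I((1+p)^{-6})$. Two integrations by parts give $|b(x)|\le C/(1+x^2)$, and $\int b=1$. Moreover
\[
T^2\,\I R_3(-t)=\int_0^\infty b(u-t)E(u)\,du .
\]
The range $u\le t/2$ contributes $O(t^{-2}\min(\sqrt t,T))=O(t^{-1/2}E(t))$. On $u\ge t/2$ the ratio $E(u)/E(t)$ is bounded, and it is $1+O(t^{-1/2})$ for $|u-t|\le\sqrt t$. The integral is therefore $E(t)(1+O(t^{-1/2}))$. This proves the claim for $t$ larger than an absolute constant.

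As $n\to\infty$ the integral converges, locally uniformly in $x=-t$, to the function with two-sided Laplace transform $e^{p^3/12}p^{-1/2}(1+p)^{-6}$. By the formula for $R_0$, that function is $\frac2{5!}\int_0^\infty\Ai(x+u)^2u^5e^{-u}du>0$. This covers bounded $t$.
\end{proof}

Put $R=R_1+\delta R_2-C_0R_3$ and $w=\I R$, with $C_0$ a large absolute constant. The function $w$ is real, and
\begin{equation}\label{e:w}
w(x)\le0\quad(x\le-\alpha-2\delta),\qquad|w(x)|\le C(1+|x|)^{-3/2}\quad(x\in\R).
\end{equation}
For $x\le-1$ these follow from the last three lemmas. For $x\ge-1$ the second bound follows by moving the contour to $\Re p=1$. Moving it further shows that $\int e^{px}w(x)\,dx=e^{\Phi_N(p)}R(p)$ for $0\le\Re p<T$.

We have $|R_3(p)|\le T^{-1}|1+p|^{-6}$ and $\delta T\to\infty$. So Lemma \ref{l:R} gives
\begin{equation}\label{e:Rsize}
R(p)\ge c\,\frac{\delta+p^{1/2}}{(1+p)^3}\quad(p\ge0),\qquad|R(p)|\le C\,\frac{\delta+|p|^{1/2}}{(1+|p|)^3}\quad(\Re p\ge0).
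\end{equation}

\subsection{Positivity of the Fourier transform}
\begin{proof}[Proof of Proposition \ref{p:upper}]
Let $J\ge2$ be an integer, to be fixed independently of $n$. Put
\[
M(s)=e^{N\Phi(s/N)}R(\kappa s)\,\frac{N-1}{N-1-s}\Big(\frac N{N-s}\Big)^{J+1},
\]
and define a radial function on $\R^n\setminus\{0\}$ by
\[
F(z)=\frac1{\pi i\,\omega_n}\int_{\Re s=0}M(s)|z|^{2s-n}\,ds .
\]
The rational factor in $M$ is $\E[e^{sS}]$, where $S\ge0$ is a sum of $J+2$ independent exponential variables with rates $N-1,N,\dots,N$. In the coordinate $x$ given by $|z|^2=e^{-\kappa x}$, the measure $F\,dz$ thus has density $\E[w(x-S/\kappa)]$. Hence $F$ is real and integrable, and $\int F|z|^{-2s}dz=M(s)$ for $0\le\Re s<n/2$. In particular $\widehat F(0)=R(0)\ge c\delta$. By \eqref{e:w},
\[
F(z)\le0\quad\text{for }|z|\ge2r,\qquad\text{where }(2r)^2=e^{\kappa(\alpha+2\delta)}.
\]
Move the contour past the simple pole at $s=n/2=N-1$. This shows that $F$ extends continuously to $0$, with
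\[
\frac{\omega_n}nF(0)=N^{J+1}e^{N\Phi(1-1/N)}R(T-\kappa)\le CN^{J+1}(2e/\pi)^N .
\]
Since $r^n\le2^{-n}n^2e^{\alpha T}$, we get $\mathrm{vol}(B(0,r))F(0)/\widehat F(0)\le n^{J+C}\A_n$. It remains to prove $\widehat F\ge0$.

\emph{Step 1: a Mellin integral for $\widehat F$.}
Put $v=\pi^2|\xi|^2$ and $j(v)={}_0F_1(n/2;-v)$, so that $\widehat F(\xi)=\int F(z)j(|z|^2v)\,dz$. For $0<\Re s<(n-1)/4$ we have the absolutely convergent Bessel integral
\[
\int_0^\infty j(v)v^{s-1}dv=\frac{\Gamma(n/2)\Gamma(s)}{\Gamma(n/2-s)}.
\]
The Mellin transform of $\widehat F$ in $v$ is this expression multiplied by $M(s)$. By \eqref{e:fe}, Mellin inversion and a contour shift, $\widehat F(\xi)$ is a positive multiple of
\begin{equation}\label{e:saddle}
\int_\R B(s)e^{\Psi(s)-\lambda s}\,dy,\qquad s=\sigma+iy,
\end{equation}
for any $\sigma\in(0,N)$. Here $\lambda=\log(\pi^2v/4N^2)$ and
\[
\Psi(s)=N\Phi(1-s/N)-J\log(1-s/N),\qquad B(s)=\frac{R(\kappa s)\gamma(s)}{s\,\gamma(N-s)} .
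\]
Write $\tau=N-\sigma$ and $\ell=\min(\sigma,\tau)$. The derivative
\begin{equation}\label{e:Psi}
\Psi'(\sigma)=\log\Big(\frac{\pi\tau}{2N}\tan\frac{\pi\sigma}{2N}\Big)+\frac J\tau
\end{equation}
increases from $-\infty$ to $\infty$ on $(0,N)$. We choose $\sigma$ with $\Psi'(\sigma)=\lambda$.

\emph{Step 2: the case $\sigma\ge J$.}
In this step the constants do not depend on $J$. On $(0,1)$ we have $\Phi''(x)\asymp x/(1-x)$, and the integral defining $\Phi$ gives $|\Phi'''(x+iy)|\le\Phi'''(x)\le C(1-x)^{-2}$. Therefore
\[
V:=\Psi''(\sigma)\asymp\frac\ell{\sigma^2}+\frac J{\tau^2},\qquad|\Psi'''(s)|\le\frac C{\sigma^2}+\frac{2J}{\tau^3}\le\frac{CV}\ell .
\]
Put $U=V\ell^2$. Then $U\ge c\min(\sigma,J)=cJ$. By \eqref{e:decay} and concavity of the logarithm,
\[
\Psi(\sigma)-\Re\Psi(s)\ge\frac\ell4\log\Big(1+\frac{y^2}{4\sigma^2}\Big)+\frac J2\log\Big(1+\frac{y^2}{\tau^2}\Big)\ge cU\log\Big(1+\frac{y^2}{\ell^2}\Big).
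\]
By \eqref{e:Rsize} we have $B(\sigma)>0$ and
\[
|B(s')|\le CB(\sigma)(1+|s'-\sigma|/\ell)^C\qquad\text{for }|\Re s'-\sigma|\le\ell/2 .
\]
Cauchy's estimate then gives $B(s)/B(\sigma)=1+O(|y|/\ell)$ for $|y|\le\ell/4$.

Substitute $y=\eta\ell/\sqrt U$ in \eqref{e:saddle}, and divide the integrand by its positive value at $\eta=0$. For bounded $\eta$ the result is $e^{-\eta^2/2}+O(U^{-1/2})$. For all $\eta$ its modulus is at most $C(1+\eta^2/U)^{C-cU}$, which is $O((1+\eta^2)^{-1})$ when $U$ is large. Its integral therefore tends to $\sqrt{2\pi}$ as $U\to\infty$, uniformly in $n$, $J$ and $\sigma$. We fix $J$ so large that $U\ge cJ$ makes the integral positive.

\emph{Step 3: the case $\sigma<J$.}
Now \eqref{e:Psi} gives $v\le CN$. Since $|j|\le1$ and $|j'|\le2/n$ on $[0,\infty)$, we have $|j(ve^{-u})-j(v)|\le C\min(1,|u|)$ for $u\in\R$. By \eqref{e:w}, $\int|w(x)|\min(1,\kappa|x|)\,dx=O(\sqrt\kappa)=O(1/T)$. Also $\E[S]=O(1/N)$. Hence
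\[
\widehat F(\xi)=\E\int w(x)\,j(ve^{-\kappa x-S})\,dx=j(v)R(0)+O(1/T).
\]
The power series of $j$ gives $j(v)=e^{-v/N}+o(1)\ge c$. As $R(0)\ge c(\log n)/T$, we conclude that $\widehat F(\xi)>0$ for large $n$.
\end{proof}

\section{The lower bound in hyperbolic space}\label{s:lower}
\begin{proposition}\label{p:lower}
There are absolute constants $C,n_0$ such that the following holds for $n\ge n_0$ and $r>0$. Let $f:\HH^n\to\R$ be radial, continuous and integrable. Assume that $f\le0$ outside $B(x_0,2r)$, that $\widehat f\ge0$ on $\R$, and that $\int f\ge0$. Then
\[
\A_n\|f\|_1\le n^C\,m_{\HH^n}(B(x_0,r))\,f(x_0).
\]
\end{proposition}

By \eqref{e:inv} we may assume $f(x_0)=1$. Put $\rho=(n-1)/2$, $u=\sinh^2(t/2)$ and $u_0=\sinh^2r$. Choose $\varepsilon\in(0,\frac12)$ with $u_0^\varepsilon\le2\min(1,\sinh r)$. In this section
\[
N=\rho+\varepsilon,\qquad A=N^2(2\pi^2u_0/N)^N .
\]
By \eqref{e:vol} and Stirling's formula,
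\[
m_{\HH^n}(B(x_0,r))\ge cn^{-1}\omega_nu_0^N\ge n^{-C}(e/2\pi)^{n/2}A .
\]
It therefore suffices to prove
\begin{equation}\label{e:goal}
\|f\|_1\le n^CAe^{-\alpha T}.
\end{equation}

\subsection{The Mellin transform}
Let $M(s)=\int f\cdot(u/u_0)^{-s}dm_{\HH^n}$. Since $N<n/2$, this function is bounded and continuous on $0\le\Re s\le N$, and holomorphic in the interior.

\begin{lemma}\label{l:strip}
For $0\le\Re s\le N/2$,
\[
|M(s)|\le C\|f\|_1\big(A/\|f\|_1\big)^{\Re s/N}\,|1+s/N|^2\,\big|e^{N\Phi(s/N)}\big| .
\]
\end{lemma}
\begin{proof}
Let $g(x)=\int\cos(\lambda x)\,d\nu(\lambda)$, with the probability measure $\nu$ from \eqref{e:inv}. By \eqref{e:mehler}, the density of $f\,dm_{\HH^n}$ in the coordinate $u$ is
\[
\frac{2(4\pi)^\rho}{\Gamma(\rho)}\int_0^\infty\big(u-\sinh^2(x/2)\big)_+^{\rho-1}g(x)\,dx .
\]
Write $s=\rho+b$. For $0<\Re b<\frac12$, Fubini's theorem and the beta integral give
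\begin{equation}\label{e:M}
M(s)=2(4\pi)^\rho u_0^s\frac{\Gamma(b)}{\Gamma(s)}I(b),\qquad I(b)=\int_0^\infty g(x)\sinh(x/2)^{-2b}dx .
\end{equation}
For $\Re b>0$ let
\[
H(b)=1+\int_0^\infty g(x)e^{-bx}dx=1+\int\frac{d\nu(\lambda)}{b+i\lambda}.
\]
Then $\Re H\ge1$, $|H(b)|\le1+1/\Re b$ and $H(\bar b)=\overline{H(b)}$. We claim that
\begin{equation}\label{e:I}
|(1-2b)I(b)|\le C(1+|b|)^2|H(b)|\qquad(0<\Re b<\tfrac12).
\end{equation}
Note that $\sinh(x/2)^{-2b}=4^be^{-bx}(1-e^{-x})^{-2b}$. For $\Re b\le\frac14$ we have $\int_0^\infty|(1-e^{-x})^{-2b}-1|\,dx\le C|b|$. Thus $4^{-b}I(b)=H(b)-1+O(|b|)$, which gives \eqref{e:I}. For $\Re b\ge\frac14$ we use
\[
(1-2b)I(b)=4^b\,\Gamma(2-2b)\int\frac{\Gamma(b+i\lambda)}{\Gamma(1-b+i\lambda)}\,d\nu(\lambda).
\]
By Stirling's formula the integrand is $O(e^{\pi|\Im b|})$, while $\Gamma(2-2b)=O((1+|b|)e^{-\pi|\Im b|})$. This proves \eqref{e:I}.

Now put
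\[
Q(s)=\frac{b(1-2b)}{H(2\varepsilon-b)}\cdot\frac{N^2}{(N+s)^4}.
\]
This function is holomorphic on $0\le\Re s\le N$, and $|Q(s)|\asymp|1+s/N|^{-2}$ for $0\le\Re s\le N/2$. Consider $Q(s)M(s)e^{-N\Phi(s/N)}$. On $\Re s=0$ its modulus is at most $C\|f\|_1$.

On the line $s=N+iy$ we have $2\varepsilon-b=\bar b$ and $|\Gamma(1+b)|\le C|s|^{1/2}|\Gamma(1+iy)|$. Moreover \eqref{e:fe} gives
\[
\frac{|\Gamma(1+iy)|}{|\Gamma(1+s)|}\le C\Big(\frac\pi{2N}\Big)^N\big|e^{N\Phi(s/N)}\big| .
\]
With \eqref{e:M} and \eqref{e:I}, the modulus on this line is therefore at most $CA$. Since $\Phi$ grows at most polynomially, the Phragm\'en--Lindel\"of form of the three lines theorem applies and gives the lemma.
\end{proof}

\subsection{Quadrature at the Airy zeros}
\begin{proof}[Proof of Proposition \ref{p:lower}]
Suppose that \eqref{e:goal} fails for every choice of $C$ and $n_0$. Then there is a sequence of data $(n,r,f)$ with $n\to\infty$ and
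\[
A/\|f\|_1\le e^{(\alpha-3\delta)T},\qquad\delta T/\log n\to\infty .
\]
Decreasing $\delta$, we may assume $\delta\to0$. Define $x$ by $u/u_0=e^{-\kappa(x+\alpha-2\delta)}$, and let $w(x)$ be the density of $f\,dm_{\HH^n}/\|f\|_1$ in this coordinate. Then
\[
\|w\|_1=1,\qquad\int w\ge0,\qquad w(x)\le0\ \text{ for }x\le-\alpha+2\delta .
\]
By Lemma \ref{l:strip}, the transform $L(p)=\int e^{px}w(x)\,dx$ satisfies
\begin{equation}\label{e:L}
|L(p)|\le C|1+p/T|^2\big|e^{\Phi_N(p)-\delta p}\big|\qquad(0\le\Re p\le T/2).
\end{equation}

\emph{Step 1: a nonzero analytic limit.}
By \eqref{e:decay}, $|L(1+iy)|\le C(1+y^2/T^2)^{-cT^2}$. Fourier inversion gives $|w(x)|\le Ce^{-x}$ and, for each $k$,
\[
\limsup_{n\to\infty}\big\|(e^xw)^{(k)}\big\|_\infty\le C\int|y|^ke^{-cy^2}dy .
\]
Along a subsequence, $w$ thus converges in every $C^k_{\rm loc}$ to a real analytic function $w_\infty$. The positive part of $w$ has mass at least $\frac12$, lies in $[-\alpha,\infty)$ and is bounded by $Ce^{-x}$. Hence $w_\infty\ne0$.

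We will find points $x_N\to-\alpha$ such that, for each fixed $k$,
\begin{equation}\label{e:flat}
\sup_{0\le\theta\le\delta}|w(x_N+\theta)|=O_k(T^{-k}).
\end{equation}
Difference quotients with step $1/T$ then show that all derivatives of $w_\infty$ vanish at $-\alpha$, a contradiction.

For $0\le\theta\le\delta$, the translate $w(\cdot+\theta)$ still satisfies \eqref{e:L}, is $O(e^{-x})$, has nonnegative integral, and is nonpositive on $(-\infty,-\alpha+\delta]$. We use only these properties, and from now on write $w$ for the translate.

\emph{Step 2: holomorphic approximation.}
Fix a small $c_0>0$. Since $\Phi$ is odd with real Taylor coefficients and leading term $\pi^2z^3/36$, we have $\Re\Phi''\ge0$ on the rectangle $0\le\Re z\le c_0$, $|\Im z|\le2c_0$, and $\Re\Phi'<0$ on its horizontal sides. By \eqref{e:decay} and $\pi^2/36<\frac12$, we also have
\[
\Re\Phi(c_0+iy)\le-\frac{c_0}8\log(1+y^2)\qquad(|y|\ge2c_0).
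\]
Define the entire function
\[
w_*(x)=\frac1{2\pi i}\int_{c_0T(1-2i)}^{c_0T(1+2i)}L(p)e^{-px}dp .
\]
Inversion on the line $\Re p=c_0T$ shows that, for a small fixed $c_1>0$,
\begin{equation}\label{e:trunc}
|w(x)-w_*(x)|\le e^{-cN}\qquad(x\in\R,\ |x|\le c_1T^2).
\end{equation}

Let $x=\Phi_N'(q)$, where $\Re q\ge0$ and $|q|/T$ is below a sufficiently small constant. Deform the path defining $w_*$ into two horizontal segments joined by a vertical segment through $q$. On the vertical segment $\Re(\Phi_N(p)-px)$ is concave and stationary at $q$. On the horizontal segments it decreases as $\Re p$ increases. Hence
\begin{equation}\label{e:wstar}
|w_*(\Phi_N'(q))|\le CT\big|e^{\Phi_N(q)-q\Phi_N'(q)-\delta q}\big| .
\end{equation}

Introduce $\zeta$ by
\[
\tfrac43\zeta^{3/2}=q\Phi_N'(q)-\Phi_N(q),\qquad\sqrt\zeta=\tfrac q2\big(1+O(q^2/T^2)\big).
\]
Near $0$, $q/T$ is a fixed odd holomorphic function of $\sqrt\zeta/T$, with real coefficients and derivative $2$ at the origin. So $\Re q\ge\Re\sqrt\zeta$ whenever $\Re\sqrt\zeta\ge0$. Since $\Phi_N'$ is even, $x=x(\zeta)=\zeta+O(\zeta^2/T^2)$ is holomorphic on a disc $|\zeta|\le cT^2$, and it is real and increasing on the real diameter.

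Choose $Z\asymp T^2$ as in Lemma \ref{l:quad}, small enough for all these statements and \eqref{e:trunc} to apply on $|\zeta|\le Z$. By \eqref{e:wstar}, the function $W(\zeta)=w_*(x(\zeta))x'(\zeta)$ satisfies
\[
|W(\zeta)|\le CT\big|e^{-\frac43\zeta^{3/2}-\delta\sqrt\zeta}\big|\qquad(|\zeta|\le Z).
\]
Put $x_N=x(a_1)=-\alpha+O(T^{-2})$. This point does not depend on $\theta$.

\emph{Step 3: proof of \eqref{e:flat}.}
Fix $k\ge1$ and put
\[
\beta=\frac\delta{2\sqrt Z}\le\frac1T,\qquad\chi(\zeta)=e^{\beta\zeta}\sum_{j<k}\frac{(-\beta\zeta)^j}{j!}.
\]
We have $0<\chi\le1$ on $(-\infty,0]$, and $|\chi-1|\le|\beta\zeta|^ke^{\beta|\zeta|}$ on $\R$. For $\zeta=Ze^{2i\varphi}$ with $|\varphi|\le\pi/2$,
\[
\Re(\beta\zeta-\delta\sqrt\zeta)=\delta\sqrt Z\,(\cos^2\varphi-\cos\varphi-\tfrac12)\le-\tfrac12\delta\sqrt Z .
\]
Since $\delta\sqrt Z/\log n\to\infty$, the error in Lemma \ref{l:quad} for $h=W\chi$ decays faster than any power of $n$. We have $|\chi|\le C_ke^{CT}$ on $[-Z,Z]$, and there are $O(N)$ nodes. So \eqref{e:trunc} allows us to replace $w_*$ by $w$, and we get
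\[
\int_{x(-Z)}^{x(Z)}w(x)\chi(\zeta(x))\,dx=\sum_{|a_j|<Z}\frac{x'(a_j)\chi(a_j)}{\Ai'(a_j)^2}\,w(x(a_j))+O_k(T^{-k}).
\]
On $x\le-\alpha$ we have $w\le0$, so neither the factor $\chi$ nor the truncation decreases the integral there. On $x\ge-\alpha$ we have $|w|\le Ce^{-x}$, so they change it by $O_k(T^{-k})$. The left side is thus at least $\int w-O_k(T^{-k})\ge-O_k(T^{-k})$.

Every term of the sum is nonpositive, because $x(a_j)\le x_N\le-\alpha+\delta$. The weight of the first term tends to $\Ai'(a_1)^{-2}>0$. Hence $|w(x_N)|=O_k(T^{-k})$, uniformly in $\theta$, which is \eqref{e:flat}.
\end{proof}

\section{Comparison of geometries}\label{s:transfer}

\subsection{From Euclidean to hyperbolic space}
\begin{lemma}\label{l:transfer}
For all $r>0$ we have $\LP(r,\HH^n)\le Cn\LP(\R^n)$.
\end{lemma}
\begin{proof}
Put $D=2\sinh r$, and let $F$ be a Euclidean witness function of radius $D/2$. Multiplying $F$ by the normalized autocorrelation of the indicator of a large ball preserves (W1)--(W3) and changes the bound arbitrarily little. So we may assume that $F$ has compact support.

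In the upper half-space model, $2\sinh(d(z,z')/2)=|z-z'|/\sqrt{z_nz_n'}$. Let
\[
\Omega=[0,L]^{n-1}\times[1,1+D],\qquad\Gamma=(L+D)\Z^{n-1}\times2D\Z,
\]
and put $k(z,z')=\sum_{y\in\Gamma}F(z-z'+y)$ for $z,z'\in\Omega$. The terms with $y\ne0$ are nonpositive. Hence $k(z,z)\le F(0)$, and $k(z,z')\le0$ if $d(z,z')\ge2r$. The periodization of $F$ has nonnegative Fourier coefficients, so $k-\widehat F(0)/\mathrm{covol}(\Gamma)$ is positive semidefinite on $\Omega\times\Omega$.

Extend $k$ by zero and set $f(x)=\int_Gk(gx_0,gx)\,dm_G(g)$. This function is radial and compactly supported, and it is continuous because $\partial\Omega$ is a null set. It satisfies (W1), and $f(x_0)\le F(0)m_{\HH^n}(\Omega)$. For $\phi$ as in (W2), the Schur product theorem gives
\[
\int f(x)\phi(x_0,x)\,dm_{\HH^n}(x)=\iint_{\Omega\times\Omega}k\phi\ge0 .
\]
For $\phi=1$ the integral is at least $\widehat F(0)m_{\HH^n}(\Omega)^2/\mathrm{covol}(\Gamma)$. Thus $f$ is a witness function, and
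\[
\frac{f(x_0)}{\int f}\le\frac{F(0)}{\widehat F(0)}\cdot\frac{\mathrm{covol}(\Gamma)}{m_{\HH^n}(\Omega)} .
\]
We have
\[
m_{\HH^n}(\Omega)=L^{n-1}\frac{1-(1+D)^{1-n}}{n-1}\ge\frac{L^{n-1}D}{1+(n-1)D}.
\]
For large $L$ it follows that $\mathrm{covol}(\Gamma)/m_{\HH^n}(\Omega)\le Cn\cosh r$. By \eqref{e:vol}, $m_{\HH^n}(B(x_0,r))\cosh r$ is comparable to the volume of a Euclidean ball of radius $D/2$. The lemma follows.
\end{proof}

\subsection{Complex and quaternionic hyperbolic spaces}
\begin{proof}[Proof of Theorems \ref{t:1} and \ref{t:3}]
Proposition \ref{p:lower}, Lemma \ref{l:transfer} and Proposition \ref{p:upper} give
\[
n^{-C}\A_n\le\LP(r,\HH^n)\le Cn\LP(\R^n)\le n^{C'}\A_n .
\]
This proves Theorem \ref{t:3} for $\R^n$ and $\HH^n$. Together with Theorem \ref{t:2}, it proves Theorem \ref{t:1}.

Now let $X$ be complex or quaternionic hyperbolic space, with the notation of Section \ref{s:rankone}. Put $X^\pm=\HH^{n\pm2\mu}$, and mark the objects belonging to $X^\pm$ with a superscript. Then $\rho^+=\rho$, $\rho^-=\rho-2\mu$ and $\A_{n\pm2\mu}\asymp\A_n$. We regard radial functions as functions of $v$. Let $D_\lambda(v)$ be $\varphi_\lambda$ multiplied by the density of $m_X$ with respect to $dv$. Consider the adjoint operators
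\[
\mathcal Jh(v)=\frac{\pi^\mu}{\Gamma(\mu)}\int_0^vh(v-y)y^{\mu-1}dy,\qquad\mathcal J^*h(v)=\frac{\pi^\mu}{\Gamma(\mu)}\int_0^\infty h(v+y)y^{\mu-1}dy .
\]
Bateman's integral says that $\mathcal J$ replaces $c$ by $c+\mu$ in $\frac{\pi^c}{\Gamma(c)}v^{c-1}{}_2F_1(a,b;c;-v)$. Applying it once directly, and once after Euler's transformation
\[
(1+v)^{a+b-c}{}_2F_1(a,b;c;-v)={}_2F_1(c-a,c-b;c;-v),
\]
we obtain
\begin{equation}\label{e:bateman}
(1+v)^{1/2}D^+_\lambda=\mathcal J\big[(1+v)^{1/2-\mu}D_\lambda\big],\qquad D_\lambda=\mathcal JD_\lambda^- .
\end{equation}

On both $X$ and $X^+$, the function $\varphi_0$ has the form ${}_2F_1(a,a;c;-v)$ with $a=n/4+O(1)$ and $c=n/2+O(1)$. By Euler's integral it is positive and decreasing, and
\[
\int_0^\infty\varphi_0\,v^{\mu-1}dv=\frac{\Gamma(\mu)\Gamma(c)\Gamma(a-\mu)^2}{\Gamma(c-\mu)\Gamma(a)^2}\le C .
\]
Suppose that $h$ is continuous, $|h|\le h(0)\varphi_0$, and $h\le0$ for $v\ge\sinh^2(2r)$. Then $\mathcal J^*h$ is continuous, satisfies the same sign condition, and
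\begin{equation}\label{e:origin}
\mathcal J^*h(0)\le C\min(1,\sinh2r)^{2\mu}\,h(0).
\end{equation}

\emph{Upper bound.} Let $f^+$ be a witness function of radius $r$ on $X^+$, and put
\[
f=(1+v)^{1/2-\mu}\mathcal J^*\big[(1+v)^{-1/2}f^+\big].
\]
By \eqref{e:bateman} at $\lambda=i\rho$ and Tonelli's theorem, $f$ is integrable on $X$. By Fubini's theorem, $\widehat f(\lambda)=\widehat{f^+}(\lambda)$ for $|\Im\lambda|\le\rho$. So $f$ is a witness function on $X$ with the same integral as $f^+$. By \eqref{e:origin}, $f(0)\le C(\tanh r)^{2\mu}f^+(0)$. By \eqref{e:vol}, the ratio of the volumes of $r$-balls in $X$ and $X^+$ is at most $n^C(\tanh r)^{-2\mu}$. Hence $\LP(r,X)\le n^C\LP(r,X^+)\le n^{C'}\A_n$.

\emph{Lower bound.} Let $f$ be a witness function of radius $r$ on $X$, and put $f^-=\mathcal J^*f$. By Harish-Chandra's formula, $\varphi^-_{i\rho}(t)$ is the spherical mean of $(\cosh t-\sinh t\cos\theta)^{2\mu}$. It therefore lies in $[1,e^{2\mu t}]$. As before, \eqref{e:bateman} shows that $f^-$ is integrable on $X^-$ and that $\widehat{f^-}(\lambda)=\widehat f(\lambda)$ for $|\Im\lambda|\le\rho$.

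By Kostant's theorem $\varphi_{i(\rho-2\mu)}$ is positive-definite on $X$. Thus $\int f^-dm_{X^-}=\widehat f(i(\rho-2\mu))\ge0$, and Proposition \ref{p:lower} applies to $f^-$. Using the sign of $f^-$ and then \eqref{e:origin}, we get
\[
\int f\,dm_X=\int f^-\varphi^-_{i\rho}\,dm_{X^-}\le e^{4\mu r}\|f^-\|_1\le\frac{n^C}{\A_n}\big(e^{2r}\min(1,\sinh2r)\big)^{2\mu}m_{X^-}(B(x_0,r))\,f(0).
\]
Finally, $e^{2r}\min(1,\sinh2r)\le3\sinh2r$, and \eqref{e:vol} gives
\[
(\sinh2r)^{2\mu}\,m_{X^-}(B(x_0,r))\le n^Cm_X(B(x_0,r)).
\]
Hence $\LP(r,X)\ge n^{-C'}\A_n$.
\end{proof}

\end{document}
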